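# Beyond the exponent 3/4 for the parity of the partition function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all large $X$ the partition function $p(n)$ is odd for at least $X^{0.78}$ integers $n\le X$, and even for at least $X^{0.78}$ of them. The best previous exponent was $3/4$. The same bound holds for all multipartition functions, for the coefficients of the $j$-function and for the traces of singular moduli. For arbitrarily large $X$, the number of odd values of $p(n)$ with $n\le X$ exceeds $X^{0.809}$.

## 1. Introduction

Define $p_k(\nu)$ by $\sum_{\nu\ge0}p_k(\nu)q^\nu=\prod_{i\ge1}(1-q^i)^{-k}$, so that $p_1=p$ is the partition function. For $b\in\{0,1\}$ put
$$N_{k,b}(X)=\#\{0\le \nu\le X:\ p_k(\nu)\equiv b \pmod 2\}.$$
The Parkin–Shanks conjecture [PS] predicts that $N_{1,0}(X)\sim N_{1,1}(X)\sim X/2$. The main lower bounds known so far, up to constant factors, are the following.

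| Source | Even values | Odd values |
|---|---|---|
| Nicolas–Ruzsa–Sárközy [NRS] | $X^{1/2}$ | $X^{1/2-o(1)}$ |
| Bellaïche–Nicolas [BN] | $X^{1/2}\log\log X$ | $X^{1/2}/(\log X)^{7/8}$ |
| Bellaïche–Green–Soundararajan [BGS] | | $X^{1/2}/\log\log X$ |
| Ono–Swaminathan and Zheng [OS] | | $X^{1/2}$ |
| Wang [W], November 2026 | $X^{3/4}/(\log X\log\log X)$ | $X^{3/4}/(\log X\log\log X)$ |

Wang's theorem concerns $k=1$. For general $k$, the best bound for odd values that I know of is the one in [BGS].

We improve all of these bounds by a power of $X$.

**Theorem 1.** *Let $\theta=(\sqrt{17}-1)/4=0.7807\ldots$. For every $k\ge1$, $b\in\{0,1\}$ and $\varepsilon>0$, and all sufficiently large $X$,*
$$N_{k,b}(X)\ge X^{\theta-\varepsilon}.$$

**Theorem 2.** *For every $k\ge1$ and $b\in\{0,1\}$,*
$$\limsup_{X\to\infty}\frac{\log N_{k,b}(X)}{\log X}\ge\frac45 .$$
*If $b=1$ and $k\in\{1,3\}$, the upper limit is at least $(1+\sqrt5)/4=0.8090\ldots$.*

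Write $J=j-744=\sum c(n)q^n$, and let $\mathbf t(D)$ be the trace of $J$ over the CM points of discriminant $-D$. Zagier [Z] proved that
$$q^{-1}-2-\sum_{D>0}\mathbf t(D)q^D=\frac{E_4(4\tau)}{\eta(4\tau)^6}\sum_{n\in\mathbb Z}(-1)^nq^{n^2}.$$
Both this series and $J$ are congruent to $q^{-1}\prod(1-q^{8i})^{-3}$ modulo 2. So the case $k=3$ gives:

**Corollary.** *Each of $c(D)$ and $\mathbf t(D)$ takes each parity for $\gg_\varepsilon X^{\theta-\varepsilon}$ positive integers $D\le X$ with $D\equiv7\pmod 8$.*

All results are unconditional. They do not give positive density, and the Parkin–Shanks conjecture remains open.

### The method

The method has an analogue in the twisted Millson theta lift of Alfes-Neumann and Schwagenscheidt [AS, Theorem 1.1], which generalizes Zagier's work. Twist by a fundamental discriminant $-D_1$ and lift $J$. The result is a weakly holomorphic form whose principal part is a multiple of $q^{-D_1}$. Up to normalization, its $D_2$-th coefficient is a sum of values of $J$ at the CM points of discriminant $-D_1D_2$, with signs given by a genus character.

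Modulo 2 the signs disappear, and for coprime odd $D_1,D_2$ only the product $D_1D_2$ matters. So one sequence supplies the coefficients of a whole family of forms. Any combination of these forms with few polar terms then gives short relations within that sequence.

In §3 we prove the version of this principle that we need by means of Hecke operators. This covers non-fundamental indices and $p(n)$ as well, and makes the proof logically independent of [AS]. The Hecke operator formulation is classical for $j$. Wang [W, §2] uses it for $p(n)$, and related identities appear in [JKZ].

Wang multiplies by fixed powers of $\eta$ and obtains relations with about $X^{1/4}$ terms. The new ingredient here is a family of weight one Eisenstein series whose level is a power of 2 growing with $X$. It yields relations with at most $X^{1/5+o(1)}$ terms on average (§4). Their right-hand sides are not explicit, because they involve partition numbers of much smaller index. We show in §5 that these terms rarely cancel, wherever the odd values lie. This gives a recursive inequality, which we solve in §6.

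## 2. Quoted results

Besides basic properties of Hecke operators, we use four known results.

**(A)** For $k=1$ and $k=3$ we have $N_{k,1}(X)\gg \sqrt X/\log\log X$ [BGS, Theorem 1, Examples 1 and 3].

**(B)** Fix a reduced residue class to a fixed modulus. For large $x$ and $x^{2/3}\le y\le x$, the interval $(x-y,x]$ contains $\gg y/\log x$ primes of that class. This classical fact is contained, for example, in [PPS].

**(C)** Let $\chi_1,\chi_2$ be primitive characters of conductors $N_1,N_2$, with $\chi_1\chi_2$ odd. Then there is a constant $c_0$ such that
$$c_0+\sum_{d,e\ge1}\chi_1(d)\chi_2(e)q^{de}\in M_1(\Gamma_0(N_1N_2),\chi_1\chi_2),$$
and $c_0=0$ if $N_1,N_2>1$ [DS, §4.8].

**(D)** Let $v$ and $N$ be even. The operator $U_2:\sum a_nq^n\mapsto\sum a_{2n}q^n$ maps $M_v(\Gamma_0(2N))$ into $M_v(\Gamma_0(N))$ [AL]. The space $M_v(\Gamma_0(4))$ has the basis $\vartheta^{2v-4i}\Psi^i$ with $0\le i\le v/2$, where $\vartheta=\sum_{n\in\mathbb Z}q^{n^2}$ and $\Psi=\sum_{n\ge 1\text{ odd}}\sigma_1(n)q^n$ [K, Chapter IV, §1].

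## 3. A reciprocity law modulo 2

Write $F[n]$ for the coefficient of $q^n$ in $F$. Since $p_{2k}(2\nu)\equiv p_k(\nu)\pmod 2$, it suffices to treat odd $k$. Fix such a $k$ and put
$$(\kappa,r)=(3,k)\ \text{ if }3\nmid k,\qquad (\kappa,r)=(1,k/3)\ \text{ if }3\mid k .$$
Then $\gcd(r,2\kappa)=1$, and so $r^2\equiv1\pmod{8\kappa}$. Implied constants may depend on $k$ and $\varepsilon$.

Let $\varphi\in\mathbb F_2((q))$ be the reduction of $J$ if $\kappa=1$, and of
$$\gamma(\tau)=E_4(3\tau)/\eta(3\tau)^8=j(3\tau)^{1/3}$$
if $\kappa=3$. Let $\Delta=q\prod(1-q^i)^{24}$. Since $E_4\equiv1\pmod 2$, in $\mathbb F_2((q))$ we have
$$\varphi=q^{-1}\prod_{i\ge1}(1-q^{8\kappa i})^{-3/\kappa},\qquad \Delta(q^\kappa)=\varphi^{-\kappa},\qquad \varphi^r=\sum_{\nu\ge0}p_k(\nu)q^{8\kappa\nu-r}.\tag{1}$$
For $m\ge 1$ coprime to $2\kappa$, define commuting operators $T_m$ on $\mathbb F_2((q))$ by
$$(T_mF)[n]=\sum_{\delta\mid\gcd(m,n)}F[mn/\delta^2].$$
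They are the reductions of the weight zero Hecke operators
$$\mathbf T_mF(\tau)=\sum_{ad=m}\ \sum_{c\bmod d}F\Big(\frac{a\tau+c}{d}\Big).$$

**Lemma 3.** *The series $T_m\varphi$ is a polynomial in $\varphi$, and $T_m\varphi=q^{-m}+O(q)$.*

*Proof.* The second claim follows from $\varphi=q^{-1}+O(q)$. For $\kappa=1$, the first claim is the classical fact that $\mathbf T_mJ\in\mathbb Z[J]$.

Let $\kappa=3$. The function $\gamma$ is invariant under $\Gamma_0(9)$ and under $\tau\mapsto-1/(9\tau)$. So is $\mathbf T_m\gamma$, because $\mathbf T_m$ commutes with the Fricke involution. The exponents of $\gamma$ are $\equiv-1\pmod3$, and those of $\mathbf T_m\gamma$ are $\equiv-m\pmod 3$.

It follows that $(\gamma^{2m}\,\mathbf T_m\gamma)(\tau/3)$ is invariant under $\tau\mapsto\tau+1$ and $\tau\mapsto-1/\tau$. It is holomorphic on the upper half-plane and meromorphic at infinity, so it is a polynomial in $j(\tau)=\gamma(\tau/3)^3$. Hence $\mathbf T_m\gamma$ is a Laurent polynomial in $\gamma$. No negative powers occur, since $\gamma$ has a zero in the upper half-plane. The coefficients are integers, since both $q$-expansions are integral and $\gamma=q^{-1}+\cdots$. ∎

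**Lemma 4.** *Suppose that all exponents in the $q$-expansions of $P,Q\in\mathbb F_2[\varphi]$ are coprime to $2\kappa$. Let $n$ be a prime larger than the pole orders of $P$ and $Q$. Then*
$$\sum_{m>0}P[-m]\,Q[mn]=\sum_{h>0}Q[-h]\,P[hn].$$

*Proof.* A polynomial in $\varphi$ that is $O(q)$ vanishes. So Lemma 3 gives $P=\sum_mP[-m]T_m\varphi$ and $Q=\sum_hQ[-h]T_h\varphi$. Since the operators commute,
$$\sum_mP[-m]\,T_mQ=\sum_hQ[-h]\,T_hP.$$
Compare the coefficients of $q^n$, noting that $n$ is coprime to every $m$ and $h$ that occurs. ∎

## 4. Short relations from Eisenstein series

Let $u\ge8$ be a power of 2, and put $w=u^2$. For an odd residue $\lambda$ modulo $u$, define
$$S_\lambda(q)=\sum_{\substack{d,e\ge1\text{ odd}\\ d\equiv\lambda e\ (\mathrm{mod}\ u)}}q^{de}\in\mathbb F_2[[q]].$$

**Lemma 5.** *The series $S_\lambda$ is a polynomial in $\Delta$ of degree at most $w/8$.*

*Proof.* Let $\psi$ be the nontrivial character modulo 4. For a character $\chi$ modulo $u$, put
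$$G_\chi=\sum_{d,e\ge 1\text{ odd}}\chi(d)\overline\chi(e)\psi(e)q^{de}.$$
We claim that $G_\chi\in M_1(\Gamma_0(w),\psi)$. If $\chi\notin\{1,\psi\}$, this follows directly from (C). If $\chi\in\{1,\psi\}$, then $G_\chi(\tau)=G(\tau)-G(2\tau)$, where $G$ is the level 4 form attached by (C) to the pair $(1,\psi)$. This proves the claim.

By orthogonality of characters, the form
$$\mathcal E=\frac2u\sum_\chi\overline\chi(\lambda)G_\chi=\sum_{\substack{d,e\ge 1\text{ odd}\\ d\equiv\lambda e\ (\mathrm{mod}\ u)}}\psi(e)q^{de}$$
has integer coefficients and reduces to $S_\lambda$.

Write $v=w/4=2^t$. Then $\mathcal E^v\in M_v(\Gamma_0(w))$, so $U_2^t(\mathcal E^v)\in M_v(\Gamma_0(4))$ by (D). Since $\mathcal E^v\equiv\mathcal E(q^v)\pmod2$, the form $U_2^t(\mathcal E^v)$ also reduces to $S_\lambda$.

The basis elements $\vartheta^{2v-4i}\Psi^i=q^i+\cdots$ have integer coefficients, so $U_2^t(\mathcal E^v)$ is an integral combination of them. Finally, $\vartheta\equiv1$ and $\Psi\equiv\sum_{n\ge1\text{ odd}}q^{n^2}\equiv\Delta\pmod 2$, and $i\le v/2=w/8$. ∎

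Define
$$A=\{a\in\mathbb Z:\varphi[a]=1\},\qquad H=\{h>0:\varphi^r[-h]=1\},$$
$$\Lambda=\{\lambda\bmod u:\ \lambda\equiv-\kappa \pmod 8\}.$$
By (1), the elements of $A$ are $\equiv-1\pmod{8\kappa}$, and $-1$ is the only negative one. The elements of $H$ are $\equiv r\pmod{8\kappa}$, and $\max H=r$.

Let $n\equiv-r\pmod{8\kappa}$. A **solution for $n$** is a quadruple $(h,a,d,e)$ with
$$h\in H,\qquad a\in A,\qquad d,e\ge1,\qquad hn=wa+\kappa de.\tag{2}$$
We have $hn\equiv-1\pmod{8\kappa}$, $8\mid w$ and $w\equiv1\pmod\kappa$. Therefore
$$hn-wa\equiv-1\pmod 8\quad\text{and}\quad \kappa\mid hn-wa\qquad(h\in H,\ a\in A).\tag{3}$$
So in every solution $d$ and $e$ are odd, and the **label** $d/e\bmod u$ lies in $\Lambda$. Let $R_\lambda(n)$ be the number of solutions for $n$ with label $\lambda$. Also put
$$W_\lambda=\{(d,e):\ d,e\ge1\text{ odd},\ d\equiv\lambda e \pmod u,\ \kappa de<w\}.$$

**Proposition 6.** *Let $\lambda\in\Lambda$, and let $n>\max(w,r)$ be a prime with $n\equiv-r\pmod{8\kappa}$. Then*
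$$\sum_{(d,e)\in W_\lambda}p_k\!\left(\frac{(w-\kappa de)\,n+r}{8\kappa}\right)\equiv R_\lambda(n)\pmod2,\tag{4}$$
*and all arguments of $p_k$ in (4) are positive integers.*

*Proof.* Put
$$P=S_\lambda(q^\kappa)\,\varphi(q^w)=S_\lambda(q^\kappa)\,\varphi^w.$$
By Lemma 5 and (1), $S_\lambda(q^\kappa)$ is a polynomial in $\varphi^{-1}$ of degree at most $\kappa w/8<w$. Hence $P\in\mathbb F_2[\varphi]$.

Expanding the product gives $P=\sum q^{wa+\kappa de}$, summed over $a\in A$ and odd $d,e\ge1$ with $d\equiv\lambda e\pmod u$. All these exponents are $\equiv-1\pmod{8\kappa}$. Taking $a=-1$ shows that $w-\kappa de\equiv1\pmod{8\kappa}$, which proves the integrality claim.

The polar part of $P$ is $\sum_{(d,e)\in W_\lambda}q^{-(w-\kappa de)}$, and $\sum_{h\in H}P[hn]\equiv R_\lambda(n)\pmod 2$. Now apply Lemma 4 with $Q=\varphi^r$. ∎

## 5. The recursive inequality

Put
$$s(L)=\#\{a\in A:a\le L\},\qquad \Phi(L)=\sum_{a\in A,\ a\le L}(L-a).$$
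The elements of $A$ are distinct integers, so
$$\Phi(L)\ge\tfrac12s(L)\big(s(L)-1\big)\qquad\text{and}\qquad\Phi(L)\ge\tfrac12L\,s(L/2).\tag{5}$$

**Proposition 7.** *For $b\in\{0,1\}$, $\varepsilon>0$ and all large integers $L$,*
$$N_{k,b}\big(16\,L\,s(L)^4(\log L)^{20}\big)\gg s(L)^2\,\Phi(L)\,L^{-\varepsilon}.$$

The proof occupies the rest of this section. We take $u$ slightly larger than $s(L)$, so that different solutions usually have different labels.

### 5.1. Parameters

Write $s=s(L)$, $\Phi=\Phi(L)$ and $\mathcal L=\log L$. By (A), we have $L^{0.49}\le s\le L$ for large $L$. Let $u$ be the power of 2 with
$$s\mathcal L^5\le u<2s\mathcal L^5,$$
and let $w=u^2$. Then $L\le u^{2.1}$ and $\log u\asymp\mathcal L$.

We have $\Phi=\int_0^{L+1}s(L-z)\,dz$, and the range $z\le\Phi/(2s)$ contributes at most $\Phi/2$. Also $\Phi/(2s)\ge(s-1)/4\ge 1$ by (5), so the integral of $dz/z$ over the remaining range is less than $2\mathcal L$. Hence there is a real $z\le L+1$ with
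$$z\ge\frac{\Phi}{2s}\gg s,\qquad z\,s(L-z)\ge\frac{\Phi}{4\mathcal L}.\tag{6}$$
Put $A_1=\{a\in A:a\le L-z\}$ and $s_1=|A_1|$. By (5) and (6), $s_1\gg s(L/2)/\mathcal L$. So for large $L$ we have $s_1\ge L^{1/3}$, and in particular $L-z>r$.

Define
$$I=\{n\in\mathbb Z:\ w(L-z)<rn\le wL\},\qquad Y=wz/r\gg u^2s .$$
Thus $I$ consists of the integers in an interval of length $Y$, and all of them exceed $\max(w,r)$. Let $\mathcal P$ be the set of primes $n\in I$ with $n\equiv-r\pmod{8\kappa}$. Since $u\ge s\ge L^{0.49}$, we have $Y\ge(wL)^{2/3}$ for large $L$. So (B) gives
$$|\mathcal P|\gg Y/\mathcal L.\tag{7}$$

Every solution $(h,a,d,e)$ for an $n\in\mathcal P$ satisfies $hn\le wL$. Hence
$$a<L\qquad\text{and}\qquad de\le B_a:=w(L-a).$$
By the Cauchy–Schwarz inequality and (6),
$$\sum_{a\in A,\ a<L}\sqrt{uB_a}\le u^{3/2}\sqrt{s\Phi}\le u^{3/2}s\sqrt{2z}\ll\frac{Ys}{\sqrt{uz}}\ll Y\sqrt{\frac su}\le\frac{Y}{\mathcal L^{5/2}}.\tag{8}$$

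Let $\mathcal D$ be the set of primes in $(u,2u]$. These primes do not divide $2\kappa r$. A nonzero integer of absolute value at most $u^3$ has at most two prime factors in $\mathcal D$.

Call a solution $(h,a,d,e)$ **marked** if $h=r$, $a\in A_1$ and $d\in\mathcal D$.

### 5.2. There are many marked solutions

**Lemma 8.** *The number of marked solutions, summed over $n\in\mathcal P$, is $\gg Ys_1/\mathcal L^2$.*

*Proof.* For any integer $n$, let
$$M_d(n)=\#\{a\in A_1: rn\equiv wa \pmod d\},\qquad M(n)=\sum_{d\in\mathcal D}M_d(n).$$
If $n\in\mathcal P$ and $a\in A_1$, then $rn-wa$ is positive, and it is divisible by $\kappa$ by (3). So $M(n)$ is the number of marked solutions for $n$.

The function $M_d$ has period $d$ and mean $s_1/d$. Put
$$m_d=M_d-\frac{s_1}d,\qquad \mu=s_1\sum_{d\in\mathcal D}\frac1d\gg \frac{s_1}{\mathcal L}.$$

Suppose that $d\ne d'$. By the Chinese remainder theorem, $m_dm_{d'}$ sums to zero over each period of length $dd'$. Since $\sum_{n\bmod d}|m_d(n)|\le2s_1$, it follows that
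$$\Big|\sum_{n\in I}m_d(n)m_{d'}(n)\Big|\le4s_1^2 .$$
For the diagonal terms, note that $|a-a'|\le u^3$ for $a,a'\in A_1$. Therefore
$$\sum_{d\in\mathcal D}\sum_{n\in I}m_d(n)^2\ll\frac Yu\sum_{d\in\mathcal D}\#\{(a,a')\in A_1^2:\ d\mid a-a'\}\le\frac Yu(us_1+2s_1^2)\ll Ys_1 .$$
Together these give
$$\sum_{n\in I}(M(n)-\mu)^2\ll Ys_1+u^2s_1^2\ll Ys_1.$$
So $M(n)<\mu/2$ for only $O(Y\mathcal L^2/s_1)=o(Y/\mathcal L)$ integers $n\in I$. The lemma now follows from (7). ∎

### 5.3. There are few collisions

A **collision** consists of an $n\in\mathcal P$, a marked solution $(r,a,d,e)$ for $n$, and a different solution $(h,a',d',e')$ for $n$ with the same label.

**Lemma 9.** *The number of collisions is $O(Ys_1/\mathcal L^{5/2})$.*

*Proof.* In a collision we have, modulo $u$,
$$de'\equiv d'e,\qquad \kappa de\equiv rn,\qquad \kappa d'e'\equiv hn.$$
All these numbers are odd, so
$$rd'^2\equiv hd^2\pmod u,\qquad hrn^2\equiv(\kappa de')^2\pmod u.\tag{9}$$
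An odd residue has at most four square roots modulo $u$. By (2), we also have
$$rn\equiv wa\pmod d,\qquad hn\equiv wa'\pmod{d'e'}.\tag{10}$$
Fix $a,h,a'$, and write $B=B_{a'}$. We write $[\cdot,\cdot]$ for the least common multiple. All variables below are at most $u^{O(1)}$, so harmonic sums over them are $O(\mathcal L)$.

*Case 1: $d'\le\sqrt{uB}$.* The collision is determined by $(d,d',n)$. By (9), each $d'$ allows at most four $d\in\mathcal D$. By (10), each pair $(d,d')$ allows
$$O\big(Y/[d,d']+1\big)$$
values of $n$. The terms $+1$ contribute $O(\sqrt{uB})$ in total. The terms $Y/[d,d']$ with $d\nmid d'$ contribute $\ll\sum_{d'}Y/(ud')\ll Y\mathcal L/u$.

It remains to sum $Y/(dt)$ over the pairs $(d,d')=(d,dt)$ that occur in a collision. For such a pair, (10) shows that $d\mid ra'-ha$.

- Suppose that $ra'\ne ha$. Since $|ra'-ha|\le u^3$, there are at most two choices of $d$. The contribution is $O(Y\mathcal L/u)$.
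- Suppose that $ra'=ha$. By (9), $rt^2\equiv h\pmod u$. If $rt^2=h$, then $h\le r$ forces $t=1$ and $h=r$. Then $a'=a$ and $d'=d$, so the two solutions coincide, which is excluded. Hence $rt^2>u$. Since $t$ lies in at most four classes modulo $u$, we get $\sum_t1/t\ll u^{-1/2}+\mathcal L/u\ll u^{-1/2}$. As $\sum_{d\in\mathcal D}1/d\le1$, the contribution is $O(Yu^{-1/2})$.

*Case 2: $d'>\sqrt{uB}$.* Then $e'<\sqrt{B/u}$, and the collision is determined by $(d,e',n)$. There are at most $\sqrt{uB}$ pairs $(d,e')$. For each pair, (10) and the second congruence in (9) confine $n$ to $O(1)$ classes modulo $u[d,e']$. Since $d$ is prime, $\sum_{e'}1/[d,e']\ll\mathcal L/d$. So this case contributes
$$\ll\sum_{d,e'}\Big(\frac Y{u[d,e']}+1\Big)\ll\frac{Y\mathcal L}u+\sqrt{uB}.$$

Now sum over $a\in A_1$, $h\in H$ and $a'\in A$ with $a'<L$. For each $a$, only $O(1)$ pairs $(h,a')$ satisfy $ra'=ha$. By (8), the number of collisions is
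$$\ll s_1\Big(\frac{sY\mathcal L}u+\frac Y{\mathcal L^{5/2}}+\frac Y{\sqrt u}\Big)\ll\frac{Ys_1}{\mathcal L^{5/2}}.\qquad∎$$

If a marked solution for $n$ has label $\lambda$ and belongs to no collision, then $R_\lambda(n)=1$. Different such solutions give different pairs $(n,\lambda)$. So Lemmas 8 and 9, together with (6), give
$$\#\{(n,\lambda)\in\mathcal P\times\Lambda:\ R_\lambda(n)=1\}\gg\frac{Ys_1}{\mathcal L^2}\gg\frac{w\Phi}{\mathcal L^3}\ge s^2\Phi.\tag{11}$$

### 5.4. The value zero is also frequent

**Lemma 10.** *For each $\lambda\in\Lambda$, we have $R_\lambda(n)=0$ for at least half of the $n\in\mathcal P$.*

*Proof.* Fix $h$ and $a$. As $n$ ranges over $\mathcal P$, the product $de$ in (2) lies in an interval of length $O(Y)$, and it determines $n$. The smaller of $d$ and $e$ is some $t\le\sqrt{B_a}$. Given $t$, the label confines the other factor to at most two classes modulo $u$, so it has $O(Y/(ut)+1)$ possible values. By (8) and (7),
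$$\sum_{n\in\mathcal P}R_\lambda(n)\ll\frac{sY\mathcal L}u+\sum_{a\in A,\ a<L}\sqrt{B_a}\ll\frac Y{\mathcal L^{5/2}}=o(|\mathcal P|),$$
uniformly in $\lambda$. ∎

### 5.5. Proof of Proposition 7

By Lemma 10, for each $\lambda$ the value $R_\lambda(n)=0$ occurs at least as often as the value $R_\lambda(n)=1$. So by (11), for any function $\beta:\Lambda\to\mathbb Z/2\mathbb Z$ there are $\gg s^2\Phi$ pairs $(n,\lambda)\in\mathcal P\times\Lambda$ with $R_\lambda(n)\equiv\beta(\lambda)\pmod 2$.

Take $\beta(\lambda)=1$ if $b=1$, and $\beta(\lambda)=|W_\lambda|+1$ if $b=0$. For each of the resulting pairs, at least one term on the left of (4) has parity $b$. Choose such a term, and let
$$\nu=\frac{(w-\kappa de)n+r}{8\kappa}$$
be its argument. Then $\nu\le w^2L\le16Ls^4\mathcal L^{20}$.

The integer $\nu$ determines $n$, which is the only prime factor of $8\kappa\nu-r$ exceeding $w$. It therefore determines the product $de<w$. By the divisor bound, this leaves $O(L^\varepsilon)$ possibilities for $\lambda$. So we have found $\gg s^2\Phi L^{-\varepsilon}$ distinct values of $\nu$ with $p_k(\nu)\equiv b\pmod 2$. ∎

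## 6. Proofs of the theorems

Put $X(L)=16L\,s(L)^4(\log L)^{20}$, and
$$\alpha_0=\liminf_{L\to\infty}\frac{\log s(L)}{\log L},\qquad\alpha_1=\limsup_{L\to\infty}\frac{\log s(L)}{\log L}.$$
These numbers depend only on $\kappa$, and $1/2\le\alpha_0\le\alpha_1\le1$ by (A). By (1),
$$s(L)=N_{3/\kappa,\,1}\Big(\frac{L+1}{8\kappa}\Big).\tag{12}$$
The choice $k=3/\kappa$ has the same value of $\kappa$, with $r=1$. So Proposition 7 also applies to the counting function in (12).

**Proof of Theorem 1.** Let $0<\alpha<\alpha_0$. By (5), we have $\Phi(L)\gg s(L)^2$ and $\Phi(L)\gg L^{1+\alpha}$. Take the geometric mean of these bounds with weights $1-t$ and $t$, where $t=2/(3+2\alpha)$. This gives
$$s(L)^2\Phi(L)\gg s(L)^{4-2t}L^{(1+\alpha)t}=\big(L\,s(L)^4\big)^{f(\alpha)},\qquad f(\alpha)=\frac{2+2\alpha}{3+2\alpha}.$$
Since $s(L+1)\le s(L)+1$, we have $X(L+1)\ll X(L)$. So every large $X$ satisfies $X(L)\le X\ll X(L)$ for some integer $L$. Applying Proposition 7, and letting $\varepsilon\to0$ and $\alpha\to\alpha_0$, we obtain
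$$\liminf_{X\to\infty}\frac{\log N_{k,b}(X)}{\log X}\ge f(\alpha_0).\tag{13}$$

First apply (13) with $k=3/\kappa$ and $b=1$. By (12), this gives $\alpha_0\ge f(\alpha_0)$, that is, $2\alpha_0^2+\alpha_0-2\ge0$. Hence $\alpha_0\ge\theta$. The function $f$ is increasing and $f(\theta)=\theta$. So (13) now proves the theorem for every odd $k$ and both $b$, and hence for every $k$. ∎

**Proof of Theorem 2.** Since $s(L)\le L+2$, there are arbitrarily large powers of two $L$ with $s(L)\le4s(L/2)$. For these $L$, (5) gives $\Phi(L)\ge L\,s(L)/8$. So Proposition 7 gives
$$N_{k,b}(X(L))\gg L^{1-\varepsilon}s(L)^3 .$$
Write $s(L)=L^\sigma$. Then $\sigma\le\alpha_1+o(1)$ and $X(L)=L^{1+4\sigma+o(1)}$. The function $(1+3\sigma)/(1+4\sigma)$ is decreasing, so
$$\limsup_{X\to\infty}\frac{\log N_{k,b}(X)}{\log X}\ge\frac{1+3\alpha_1}{1+4\alpha_1}\ge\frac45 .$$
For $k=3/\kappa$ and $b=1$, the left side equals $\alpha_1$ by (12). Hence $4\alpha_1^2-2\alpha_1-1\ge0$, which gives $\alpha_1\ge(1+\sqrt5)/4$. ∎
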